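# A compact test space for the Radon–Nikodým property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct one compact metric space that bi-Lipschitz embeds into a Banach space if and only if that Banach space fails the Radon–Nikodým property (RNP). The distortion is bounded by an absolute constant, and the space can be chosen to be a Cantor set or a geodesic space. This solves Ostrovskii's test-space problem for the RNP. We also show that differentiation does not account for all obstructions to embedding into RNP spaces, answering three questions of Gartland.

## 1. Introduction

All Banach spaces are real. We write $c_X(M)$ for the infimal distortion of a bi-Lipschitz embedding of a metric space $M$ into a Banach space $X$, with $c_X(M)=\infty$ if there is none.

### Previous work

Bourgain [3] characterized superreflexivity by the non-embeddability of a fixed family of metric spaces, the binary trees. In 2009 Johnson asked for a metric characterization of the RNP (see [9]). The best known answers are due to Ostrovskii.

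* A **dual** Banach space fails the RNP if and only if it contains a bi-Lipschitz copy of the infinite diamond [9].
* A Banach space fails the RNP if and only if it contains a bi-Lipschitz copy of **some** thick family of geodesics [10].
* That family must depend on the Banach space: each thick family fails to embed into some space without the RNP [9, 10]. This rests on a construction of Bourgain and Rosenthal [4].

Ostrovskii therefore asked whether a single *test space*, or a fixed family of test spaces, characterizes the RNP ([9, Problem 1.4], [11, Problem 3.7]). Recent work of Basset, Lancien and Procházka [2] characterizes related ordinal indices, using embeddings that control specified pairs of points.

The complementary problem is to understand why a metric space can fail to embed into every RNP space. The principal tool is the differentiation theorem of Cheeger and Kleiner [6], whose non-embedding consequences were recently extended in [5]. Gartland [7] showed that thick families also satisfy a weak differentiation criterion. He asked the following, for complete metric spaces.

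* **(Q1)** Is the Cheeger–Kleiner criterion necessary for non-embeddability into RNP spaces?
* **(Q3)** If a space embeds locally into RNP spaces, does it embed into one? (See also [8, Question 1.1].)
* **(Q5)** If a space embeds into an RNP space, does it embed into one with universally bounded distortion?

His question (Q4), on discrete spaces, has a positive answer by [1].

### Results

**Theorem A.** *There is a compact metric space $T$, homeomorphic to the Cantor set, such that for every Banach space $X$,*
$$c_X(T)\le 10^4\ \text{ if $X$ fails the RNP},\qquad c_X(T)=\infty\ \text{ if $X$ has the RNP}.$$
*There is also a compact geodesic space with these two properties, with a larger absolute constant.*

The space $T$ is assembled from the following spaces.

**Theorem B.** *For each $n\ge1$ there is a compact metric space $T_n$, bi-Lipschitz equivalent to a subset of $\mathbb R^{n+1}$, such that*
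$$c_X(T_n)\le 600\ \text{ if $X$ fails the RNP},\qquad c_X(T_n)\ge 2^n\ \text{ if $X$ has the RNP}.$$

**Theorem C.**

1. *For every finite Borel measure $\mu$ on $T$ and every $\delta>0$, there is a compact $K\subset T$ with $\mu(T\setminus K)<\delta$ that embeds with distortion at most $10^4$ into the reflexive space $(\bigoplus_m\ell_\infty^m)_{\ell_2}$.*
2. *There is a proper metric space that embeds into no RNP space, although each of its points has a neighbourhood that is bi-Lipschitz equivalent to a subset of a Euclidean space.*

Theorem B answers (Q5) negatively, and Theorem C(2) answers (Q3) negatively. A positive answer to (Q1) would imply a positive answer to (Q3) for separable spaces [7, Section 10], so (Q1) also has a negative answer.

Gartland's (Q2) asks, informally, whether some weaker differentiation criterion is necessary. Theorem C(1) excludes every criterion that fixes a measure and gives distortion bounds which persist on compact subsets of nearly full measure.

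### Idea of the construction

We repeatedly replace an $n$-dimensional cube by $n+2$ sheets. For $k\le n$, sheet $k$ oscillates in the $k$-th coordinate between two higher sheets. An embedding that does not bend in this coordinate loses a factor of $2$. If it bends in no coordinate, it loses $2^n$.

Sheet $k$ is long in the coordinates $1,\dots,k$ and very thin in the others. On entering it, an embedding must preserve the averages of its first $k$ partial derivatives, but it may reset the others. So if the distortion is below $2^n$, the lowest coordinate that bends infinitely often along a suitable random branch produces a divergent martingale.

In a space without the RNP, a coordinate can bend infinitely often, but it may have to wait arbitrarily long between bends. The waiting time is known at the moment when the higher coordinates can be reset. We supply those coordinates with finite dyadic trees deep enough to outlast the wait. As a result, at most one coordinate is unable to bend at any time.

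Extracting martingales from embeddings, and subdividing along a convex combination before bending, are ideas from Ostrovskii's papers [9, 10]. The finite trees are obtained by the classical argument of James.

### Quoted results

Besides basic functional analysis, we use Dvoretzky's theorem, Lévy's conditional Borel–Cantelli lemma, and the following two facts.

**Fact 1** (see [12, Chapter 2]). In an RNP space, every uniformly bounded martingale converges almost surely. A space without the RNP has a separable closed subspace without the RNP.

**Fact 2** (Schachermayer, Sersouri and Werner [13]). If $X$ is separable and fails the RNP, there is a nonempty closed convex set $C\subset B_X$ such that every extreme point of the weak\* closure of $C$ in $X^{**}$ has distance greater than $1/2$ from $X$.

## 2. The spaces $T_n$

Fix $n\ge1$, and let $|\cdot|$ be the Euclidean norm. Put
$$\gamma=10^{-5},\qquad \varepsilon=4^{-n}\gamma .$$
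Choose an even integer $N\ge n/\varepsilon$, and put $N_t=N^{t+1}$ for $t\ge0$. Define scales by
$$r_0=1,\qquad \rho_t=\frac{r_t}{N_t},\qquad \sigma_t=\frac{\rho_t}{N_t},\qquad g_t=\frac{\sigma_t}{N_t},\qquad r_{t+1}=\sigma_t-g_t .$$
Then
$$\rho_{t+1}\le g_t/N,\qquad g_t\le\varepsilon\rho_t. \tag{2.1}$$

**Sheets.** Let $\theta(a)=\operatorname{dist}(a,2\mathbb Z)$. For $1\le l\le n+2$ and $u\in\mathbb R^n$, define $c^l(u)=(c^l_j(u))_{j=0}^n$ by
$$
c^l_j(u)=\begin{cases}0,&j<l-1,\\ 1,&j=l-1,\\ \theta(u_j),&j\ge l.\end{cases}
$$
We use the norm $\|c\|_*=\max_{0\le j\le n}4^j|c_j|$. Each $c^l$ is $4^n$-Lipschitz. For $l<l'$, inspection of coordinate $l-1$ gives
$$1\le\|c^l(u)-c^{l'}(u')\|_*\le4^n\qquad(u,u'\in\mathbb R^n). \tag{2.2}$$
For $0\le l\le n+2$, put
$$S_l=\{u\in\mathbb R^n:u_j\in\mathbb Z\text{ for all }j>l\},\qquad G_l^t=S_l\cap(N_t^{-1}\mathbb Z)^n\cap[0,N_t)^n .$$
These sets increase with $l$, and $S_l=\mathbb R^n$ for $l\ge n$.

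**Nodes.** We define a finitely branching rooted tree. A node $Q$ of generation $t$ carries a cube $a_Q+[0,r_t]^n$, and the root carries $[0,1]^n$. The children of $Q$ are the symbols
$$Q[l,u],\qquad 1\le l\le n+2,\quad u\in G_l^t,$$
with $a_{Q[l,u]}=a_Q+\rho_tu$. We call $l$ the *type* of the child.

The cube of a child lies in the cube of its parent. Distinct children of the same type have cubes at distance at least $g_t$. Children of different types may have the same cube.

**The metric.** Let $T_n$ be the set of infinite branches $x=(Q_0,Q_1,\dots)$. Let $s(x)$ be the common point of the cubes along $x$. Let $l_t(x)$ be the type of $Q_{t+1}$, and put $w_t(x)=(s(x)-a_{Q_t})/\rho_t$. Define
$$
d(x,x')=\max\Big\{|s(x)-s(x')|,\ \sup_{t\ge0}\varepsilon\rho_t\big\|c^{l_t(x)}(w_t(x))-c^{l_t(x')}(w_t(x'))\big\|_*\Big\}.
$$

**Lemma 2.1.** *Suppose that the last common node of $x\ne x'$ has generation $t$. Write $l,w$ for $l_t(x),w_t(x)$, and $l',w'$ for $l_t(x'),w_t(x')$. Put $\Delta=s(x)-s(x')$. Then*
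$$d(x,x')=\max\{|\Delta|,\ \varepsilon\rho_t\|c^l(w)-c^{l'}(w')\|_*\}\ge g_t .$$
*If $l=l'$, then $d(x,x')=|\Delta|$. If $l\ne l'$, then $d(x,x')\ge\varepsilon\rho_t$.*

*Proof.* The terms of the supremum with index less than $t$ are at most $\gamma|\Delta|$. If $l=l'$, the same holds for the term with index $t$, and $|\Delta|\ge g_t$. If $l\ne l'$, that term is at least $\varepsilon\rho_t\ge g_t$ by (2.2). All later terms are at most $\gamma\rho_{t+1}\le g_t$. ∎

Thus $d$ is a metric, and the branches through a node of generation $t$ form a set of diameter at most $\sqrt n\,r_t$. So $d$ induces the usual topology on branches, and $T_n$ is a Cantor set.

The map
$$x\longmapsto\Big(s(x),\ \sum_{i\ge0}\rho_i\,l_i(x)\Big)\in\mathbb R^{n+1}$$
is bi-Lipschitz, with constants depending on $n$. Indeed, in the notation of Lemma 2.1, the difference of the last coordinates is $\rho_t(l-l')$ up to an error of at most $2(n+1)\rho_{t+1}\le g_t/2$. Both distances are therefore comparable to $|\Delta|$ if $l=l'$, and to $\max\{|\Delta|,\rho_t\}$ otherwise.

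## 3. The lower bound in RNP spaces

Let $f:T_n\to X$ satisfy
$$d(x,x')\le\|f(x)-f(x')\|\le L\,d(x,x').$$
In this section, constants in $O(\cdot)$ depend only on $n$ and $L$. The symbol $\mathbb E_{u\in G}$ denotes the uniform average over a finite set $G$.

For a node $Q$, let $x_Q$ be the branch through $Q$ that afterwards always takes the child $[n,0]$. Then $s(x_Q)=a_Q$. Put $F(Q)=f(x_Q)$.

Let $Q$ have generation $t$, and let $1\le k\le n$. Let $F_k^-(Q)$ and $F_k^+(Q)$ be the averages of $F(Q[n,u])$ over those $u\in G_n^t$ with $u_k=0$ and with $u_k=N_t-1/N_t$, respectively. Define the averaged partial derivative
$$A_k(Q)=\frac{F_k^+(Q)-F_k^-(Q)}{r_t}.$$
By Lemma 2.1, $\|A_k(Q)\|\le L$.

Consider a row of consecutive children $Q^i=Q[l,u+ie_k/N_t]$, $0\le i\le m$, where $k\le l$. The points used to define $F_k^+(Q^i)$ and $F_k^-(Q^{i+1})$ pair off at distance $g_t+\sigma_{t+1}\le2g_t$, by Lemma 2.1. Also $F(Q^i)=F_k^-(Q^i)+O(\sigma_t)$. Telescoping, and using $r_{t+1}=\sigma_t-g_t$, we get
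$$F(Q^m)-F(Q^0)=\sigma_t\sum_{i<m}A_k(Q^i)+O(\sigma_t+mg_t). \tag{3.1}$$

**Lemma 3.1.** *If $1\le j\le k\le n$ and $k\le l\le n+2$, then*
$$\mathbb E_{u\in G_k^t}\,A_j(Q[l,u])=A_j(Q)+O(1/N_t).$$

*Proof.* The set $G_k^t$ splits into complete rows in direction $j$, each with $N_t^2$ points. Divide (3.1) by $r_t=N_t^2\sigma_t$. It shows that the average of $A_j$ along a row equals the difference of the two end values of $F$, divided by $r_t$, up to $O(1/N_t)$.

Let $u\mapsto\hat u$ be the map $G_n^t\to G_k^t$ that rounds down the coordinates with index greater than $k$. It preserves $u_j$, and its fibres have equal size. By Lemma 2.1, $F(Q[l,\hat u])=F(Q[n,u])+O(\rho_t)$. So the averages of the end values over all rows are $F_j^\pm(Q)+O(\rho_t)$. Since $\rho_t/r_t=1/N_t$, the lemma follows. ∎

Define the *bending* of $f$ at $Q$ by
$$b(Q)=\max_{1\le k\le n,\ k\le l\le n+2}\ \mathbb E_{u\in G_k^t}\|A_k(Q[l,u])-A_k(Q)\|. \tag{3.2}$$

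**Lemma 3.2.** *For every node $Q$ of generation $t$, we have $2^n\le L+O(b(Q)+1/N_t)$.*

*Proof.* Write $\Phi_l(u)=F(Q[l,u])/\rho_t$. For $0\le k\le n$ and $u\in G_k^t$, put
$$\lambda_k(u)=1+\min\{j>k:u_j\text{ is odd}\},$$
where $\min\varnothing=n+1$. The vectors $c^{k+1}(u)$ and $c^{\lambda_k(u)}(u)$ both have entries $0$ for $j<k$ and $\theta(u_j)$ for $j>k$. At $j=k$ their entries are $1$ and $0$, respectively. Hence $x_{Q[k+1,u]}$ and $x_{Q[\lambda_k(u),u]}$ are at distance $\varepsilon\rho_t4^k$. The numbers
$$\Gamma_k=\mathbb E_{u\in G_k^t}\|\Phi_{k+1}(u)-\Phi_{\lambda_k(u)}(u)\|$$
therefore satisfy $\Gamma_n\ge\varepsilon4^n$ and $\Gamma_0\le\varepsilon L$. It suffices to prove that
$$\Gamma_k\le2\Gamma_{k-1}+O(b(Q)+1/N_t)\qquad(1\le k\le n). \tag{3.3}$$

Fix $k$. For $u\in G_k^t$, put $p=2\lfloor u_k/2\rfloor$. Let $I(u)$ consist of the $2N_t$ points of $G_k^t$ that agree with $u$ outside coordinate $k$ and have $k$-th coordinate in $[p,p+2)$. Since $N_t$ is even, these sets partition $G_k^t$. Let $u^0,u^1\in I(u)$ have $k$-th coordinates $p$ and $p+1$.

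For $l\ge k$, put $H_l(u)=\Phi_l(u)-u_kA_k(Q)$. By (3.1),
$$\operatorname{diam}H_l(I(u))\le\frac1{N_t}\sum_{v\in I(u)}\|A_k(Q[l,v])-A_k(Q)\|+O(1/N_t).$$
The average of the right side over $u\in G_k^t$ is at most $2b(Q)+O(1/N_t)$.

Put $\lambda=\lambda_k(u)$. Then
$$
\begin{aligned}
\Phi_{k+1}(u)-\Phi_\lambda(u)={}&[\Phi_{k+1}(u^1)-\Phi_k(u^1)]+[\Phi_k(u^0)-\Phi_\lambda(u^0)]\\
&+[H_{k+1}(u)-H_{k+1}(u^1)]+[H_k(u^1)-H_k(u^0)]+[H_\lambda(u^0)-H_\lambda(u)].
\end{aligned}
$$
We have $\lambda_{k-1}(u^1)=k+1$ and $\lambda_{k-1}(u^0)=\lambda$. When $u$ is uniform in $G_k^t$, the points $u^0$ and $u^1$ are uniform in the two halves of $G_{k-1}^t$ on which the $k$-th coordinate is even and odd. So the average norms of the first two brackets add up to $2\Gamma_{k-1}$. The norms of the last three brackets add up to at most $\sum_{l\ge k}\operatorname{diam}H_l(I(u))$. This proves (3.3). ∎

**Proposition 3.3.** *If $X$ has the RNP, then $L\ge2^n$.*

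*Proof.* Suppose $L<2^n$. By Lemma 3.2, there are $\beta>0$ and $t_1$ such that $b(Q)\ge\beta$ at all nodes of generation at least $t_1$.

At each node choose a pair $(k(Q),l(Q))$ attaining the maximum in (3.2). Define a random branch by $Q_{t+1}=Q_t[l(Q_t),u]$, with $u$ uniform in $G^t_{k(Q_t)}$. Let $\mathcal F_t$ be the $\sigma$-algebra generated by $Q_t$.

The sequence $k(Q_t)$ takes finitely many values. Hence there are fixed $k$ and $t_0\ge t_1$ for which the event
$$\Omega=\{k(Q_t)\ge k\text{ for all }t\ge t_0,\text{ with equality infinitely often}\}$$
has positive probability. Let $\tau$ be the first $t\ge t_0$ with $k(Q_t)<k$, and put $Z_t=A_k(Q_{\min(t,\tau)})$ for $t\ge t_0$.

By Lemma 3.1,
$$\|\mathbb E(Z_{t+1}-Z_t\mid\mathcal F_t)\|=O(1/N_t).$$
These bounds are summable. Subtracting the accumulated conditional means from $Z_t$ leaves a uniformly bounded martingale. By Fact 1, $Z_t$ converges almost surely.

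On $\Omega$, however, $\mathbb E(\|Z_{t+1}-Z_t\|\mid\mathcal F_t)\ge\beta$ for infinitely many $t$. The increments have norm at most $2L$, so at those times
$$\mathbb P(\|Z_{t+1}-Z_t\|\ge\beta/2\mid\mathcal F_t)\ge\frac{\beta}{4L}.$$
By the conditional Borel–Cantelli lemma, almost surely on $\Omega$ infinitely many increments have norm at least $\beta/2$. This is a contradiction. ∎

## 4. A criterion for embedding

Let $X$ be a Banach space, and let $J:\mathbb R^n\to X$ be linear with $|v|\le\|Jv\|\le2|v|$.

A *direction* is a vector $z\in B_X$, together with a chosen functional $z^*\in B_{X^*}$, such that
$$z^*(z)\ge\tfrac14,\qquad z^*\circ J=0.$$
Two directions $z,\tilde z$ are *independent* if $|z^*(\tilde z)|\le1/100$ and $|\tilde z^*(z)|\le1/100$.

### One generation

*Local data* at generation $t$ consist of:

* at most one index $k\in\{1,\dots,n\}$, called *idle*;
* pairwise independent directions $z_j$, one for each non-idle $j\in\{0,\dots,n\}$;
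* if there is an idle index, a function $\zeta:\mathbb R\to X$ that is $4$-Lipschitz, bounded by $4$, and affine on each interval $[i/N_t,(i+1)/N_t]$.

The data define maps $P_l:S_l\to X$ for $1\le l\le n+2$. If no index is idle, put
$$P_l(u)=\sum_{j=0}^n4^jc_j^l(u)z_j.$$
If $k$ is idle, let $h(a,b)=a+2b(1-a)$ and put
$$P_l(u)=\sum_{j\ne k-1,k}4^jc^l_j(u)z_j+4^{k-1}h\big(c^l_{k-1}(u),c^l_k(u)\big)z_{k-1}+4^k\zeta(u_k).$$
The second formula places sheet $k$ midway between its two neighbours, and moves all sheets by the same function. On $[0,1]^2$ we have $0\le h\le2$ and
$$|h(a,b)-h(a',b')|\le|a-a'|+2|b-b'|. \tag{4.1}$$

**Lemma 4.1.**

**(a)** *$P_l$ is bounded by $6\cdot4^n$ and is $6\cdot4^n$-Lipschitz.*

**(b)** *For $u\in G_l^t$, the map $P_l$ is affine on $S_l\cap(u+[0,1/N_t]^n)$. Its partial derivatives there, for $1\le j\le\min(l,n)$, satisfy*
$$4^{-j}D_jP_l(u)=\begin{cases}\zeta'(u_j+),&j\text{ idle},\\ \pm z_l,&j=l\text{ not idle},\\ 0,&\text{otherwise}.\end{cases}$$

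**(c)** *Let $l<l'$ and $u\in S_l$. Put $m=\|c^l(u)-c^{l'}(u)\|_*$ and $W=P_l(u)-P_{l'}(u)$. Then $\|W\|\le3m$, and $|z_j^*(W)|\ge m/32$ for some $j$.*

*Proof.* Part (a) follows from the bounds on $h$ and $\zeta$, and from $\sum_{j\le n}4^j\le\frac43\,4^n$.

For (b), the only entry of $c^l$ that can vary on the given set is $c^l_l=\theta(u_l)$, which has slope $\pm1$. Suppose $k$ is idle. If $l=k$, this entry has no effect, because $h(1,b)=1$. If $l=k-1$, then $c^l_k\in\{0,1\}$, and $h(a,0)=a$, $h(a,1)=2-a$. The other cases are immediate.

For (c), put $\delta_j=|c_j^l(u)-c_j^{l'}(u)|$. Since $u\in S_l$, every entry of the two vectors is $0$ or $1$, except possibly $c^l_l(u)$. Hence
$$\sum_j4^j\delta_j\le\tfrac43m+m\le3m.$$
The $\zeta$ terms cancel, so the definition of $P_l$ gives an expression $W=\sum_j\alpha_jz_j$. We claim that
$$\sum_j|\alpha_j|\le3m,\qquad\max_j|\alpha_j|\ge m/4. \tag{4.2}$$

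This is clear if no index is idle. Suppose $k$ is idle. Let $(a,b)$ and $(a',b')$ be the entries in positions $(k-1,k)$ of $c^l(u)$ and $c^{l'}(u)$. In view of (4.1), it suffices to show that
$$|h(a,b)-h(a',b')|\ge\max\{|a-a'|,|b-b'|\}.$$
If $l'\le k$, then $l<k$, so $b=b'=\theta(u_k)\in\{0,1\}$, and equality holds. If $l'>k$, then $a'=0$ and $b'\in\{0,1\}$. In that case
$$|h(a,b)-h(0,b')|=a+2(1-a)|b-b'|\ge\max\{a,|b-b'|\}.$$

This proves (4.2), and thus $\|W\|\le3m$. For an index maximizing $|\alpha_j|$, independence gives $|z_j^*(W)|\ge m/16-3m/100\ge m/32$. ∎

### All generations

Let $K\subset T_n$. A *node of $K$* is a node lying on a branch in $K$. A *labelling* of $K$ assigns to each node $Q$ of $K$ local data, and vectors $y_1(Q),\dots,y_n(Q)$ of norm at most $2$. We require the following whenever $Q'=Q[l,u]$ is a node of $K$, with $P_l$ defined by the data at $Q$.

* **(C1)** For $j\le l$, $\ y_j(Q')=y_j(Q)+4^{-j}D_jP_l(u)$.
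* **(C2)** For $j>l$, the vector $y_j(Q')$ depends only on $Q$, $l$ and $j$, and not on $u$.

**Proposition 4.2.** *If $K$ has a labelling, then $K$ embeds into $X$ with distortion at most $600$.*

*Proof.* Define
$$\Lambda_Qv=Jv+\varepsilon\sum_{j=1}^n4^jv_j\,y_j(Q).$$
Then $\|\Lambda_Q-J\|\le3\gamma$. We define affine maps $f_Q:\mathbb R^n\to X$ with linear part $\Lambda_Q$. At the root let $f_Q=\Lambda_Q$. If $Q$ has generation $t$ and $Q'=Q[l,u]$, let
$$f_{Q'}(s)=f_Q(a_{Q'})+\varepsilon\rho_tP_l(u)+\Lambda_{Q'}(s-a_{Q'}).$$

Let $s$ belong to the cube of $Q'$, and put $w=(s-a_Q)/\rho_t$. Let $\hat w\in S_l$ be obtained by rounding down the coordinates of $w$ with index greater than $l$. By (C1) and Lemma 4.1(b),
$$f_{Q'}(s)=f_Q(s)+\varepsilon\rho_tR_l(w), \tag{4.3}$$
where
$$R_l(w)=P_l(\hat w)+\sum_{j>l}4^j(w_j-\lfloor w_j\rfloor)\big(y_j(Q')-y_j(Q)\big).$$
By (C2), this formula is the same for all children of $Q$ of type $l$.

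Regard $R_l$ as a function on the set where $w_j-\lfloor w_j\rfloor\le1/2$ for all $j>l$. On this set, those floor functions are $2$-Lipschitz and those fractional parts are $1$-Lipschitz. Hence $R_l$ is $18\cdot4^n$-Lipschitz and bounded by $12\cdot4^n$. It agrees with $P_l$ on $S_l$.

For $x=(Q_t)\in K$, put $f(x)=\lim_tf_{Q_t}(s(x))$. By (4.3) and (2.1), the limit exists and
$$\|f(x)-f_{Q_{t+1}}(s(x))\|\le12\gamma\sum_{i>t}\rho_i\le\gamma g_t.$$

Let $x\ne x'$ belong to $K$. Use the notation of Lemma 2.1, and put $\delta=d(x,x')$. Since $\delta\ge\max\{g_t,|\Delta|\}$, we have
$$f(x)-f(x')=J\Delta+\varepsilon\rho_t\big(R_l(w)-R_{l'}(w')\big)+E,\qquad\|E\|\le5\gamma\delta. \tag{4.4}$$

*Case 1: $l=l'$.* Here $\delta=|\Delta|$, and $f(x)-f(x')$ is within $23\gamma\delta$ of $J\Delta$. Its norm lies between $\delta/2$ and $3\delta$.

*Case 2: $l<l'$.* Let $Q[l,u]$ be the node of generation $t+1$ on $x$. Then
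$$\rho_t|w-u|\le\sqrt n\,\rho_t/N_t\le\varepsilon\rho_t\le\delta,\qquad \rho_t|w'-u|\le2\delta.$$
Take $m$ and $W$ as in Lemma 4.1(c), and put
$$V=J\Delta+\varepsilon\rho_tW,\qquad M=\max\{|\Delta|,\varepsilon\rho_tm\}.$$
Since $u\in S_l\subset S_{l'}$, replacing $w$ and $w'$ by $u$ in (4.4) and in Lemma 2.1 gives
$$\|f(x)-f(x')-V\|\le59\gamma\delta,\qquad|M-\delta|\le3\gamma\delta.$$

We have $\|V\|\le5M$. The functionals $z_j^*$ vanish on $J\Delta$, so Lemma 4.1(c) gives $\varepsilon\rho_tm\le32\|V\|$. It follows that $|\Delta|\le\|V\|+3\varepsilon\rho_tm\le97\|V\|$. Thus $M/97\le\|V\|\le5M$.

Since $\gamma=10^{-5}$, in both cases
$$\delta/110\le\|f(x)-f(x')\|\le5.1\,\delta .$$
The distortion is at most $561$. ∎

## 5. Labellings in spaces without the RNP

A *reserve of depth $m\ge0$* is a finite dyadic tree of vectors $(y_\omega)$, indexed by sign strings of length at most $m$, together with directions $z_\omega$ for $|\omega|<m$, such that
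$$y_{\omega\pm}=y_\omega\pm z_\omega.$$
Its *root* is $y_\varnothing$. If $m\ge1$, its *first direction* is $z_\varnothing$, and it has two *halves*: the reserves of depth $m-1$ rooted at $y_+$ and $y_-$. Two reserves, or sets of directions, are *independent* if each direction of one is independent of each direction of the other.

Let $X$ fail the RNP. By Fact 1 we may assume that $X$ is separable. Dvoretzky's theorem provides $J$. Take $C$ from Fact 2, and put
$$U=C+\{x\in X:\|x\|<1\}\subset2B_X.$$

**Lemma 5.1.** *Let $y\in U$, let $m\ge1$, and let $\mathcal D$ be a finite set of directions. There is a finite list of reserves of depth $m$ in $U$, each independent of $\mathcal D$, whose roots have arithmetic mean $y$.*

*Proof.* Let $R$ be the set of roots of depth-$m$ reserves that lie in $C$ and are independent of $\mathcal D$. We first show that $R$ meets every nonempty slice $\{x\in C:\psi(x)>\alpha\}$, where $\psi\in X^*$.

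By the Krein–Milman theorem, the weak\* closure of $C$ has an extreme point $\xi$ with $\xi(\psi)>\alpha$. Let $E$ be the span of $J(\mathbb R^n)$ and the vectors in $\mathcal D$. For $i=1,\dots,2^m$, choose successively $\varphi_i\in B_{X^*}$ and $x_i\in C$ such that:

* $\varphi_i$ vanishes on $E+\operatorname{span}(x_1,\dots,x_{i-1})$, and $\xi(\varphi_i)>1/2$;
* $\varphi_j(x_i)>1/2$ for all $j\le i$, and $\psi(x_i)>\alpha$;
* $|z^*(x_i)-\xi(z^*)|<1/100$ for all $z\in\mathcal D$.

The functional $\varphi_i$ exists because, for every finite-dimensional $F\subset X$, the norm of $\xi$ on $F^\perp$ equals $\operatorname{dist}(\xi,F)>1/2$. The point $x_i$ exists because the remaining conditions describe a weak\* neighbourhood of $\xi$.

Place $x_1,\dots,x_{2^m}$ in order at the leaves of a dyadic tree, with $-$ before $+$. At each other vertex place the mean of the leaves below it. Each $z_\omega$ is then half the difference of the means of two adjacent blocks. Let $z_\omega^*=\varphi_i$, where $i$ is the first index of the later block.

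We have $\|z_\omega\|\le1$ and $z_\omega^*(z_\omega)>1/4$. The functional $z_\omega^*$ vanishes on $E$, and $|z^*(z_\omega)|\le1/100$ for $z\in\mathcal D$. So the root belongs to $R$, and it lies in the slice.

By the Hahn–Banach theorem, $\operatorname{conv}R$ is dense in $C$. Since $\operatorname{dist}(y,C)<1$, some arithmetic mean $y'$ of elements of $R$, with repetitions allowed, satisfies $\|y-y'\|<1$. Translate the corresponding reserves by $y-y'$. ∎

**Proposition 5.2.** *$T_n$ has a labelling in $X$.*

*Proof.* Fix a direction $z_0$, which exists by Lemma 5.1. We assign a state to every node, by induction on the generation.

**States.** A state at generation $t$ contains reserves $\mathcal B_1,\dots,\mathcal B_n$ in $U$, independent of each other and of $z_0$. It is of one of two kinds.

* It is *ready* if all these reserves have positive depth.
* It is *waiting at $k$* if $\mathcal B_k$ has depth zero and all the others have positive depth.

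A state waiting at $k$ also records a *refill* and a *deadline*. The refill is a list $\mathcal E_0,\dots,\mathcal E_{p-1}$ of depth-one reserves in $U$. Each is independent of $z_0$ and of all the $\mathcal B_j$, and their roots have mean equal to the root of $\mathcal B_k$. The deadline is an integer $\tau\ge t$ such that
$$N_\tau\ge p,\qquad \operatorname{depth}\mathcal B_j\ge\tau-t+2\quad\text{for all }j>k. \tag{5.1}$$
At the root node we choose a ready state, by applying Lemma 5.1 successively $n$ times.

**Labels.** Let $y_j(Q)$ be the root of $\mathcal B_j$. For each reserve of positive depth, let $z_j$ be its first direction. A ready state has no idle index. In a state waiting at $k$, the index $k$ is idle.

In a waiting state with $t<\tau$, put $\zeta=0$. If $t=\tau$, let $\zeta$ be the continuous function with $\zeta(0)=0$ and
$$\zeta'=\operatorname{root}(\mathcal E_{i\bmod p})-y_k(Q)\quad\text{on }\big(i/N_t,(i+1)/N_t\big).$$
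This function is $4$-Lipschitz and has period $p/N_t\le1$, so it is bounded by $4$. We have thus defined valid local data.

**Transitions.** The state of $Q[l,u]$ is obtained from that of $Q$ in three steps.

*Step 1: spend.* If $l\le n$ and $l$ is not idle, replace $\mathcal B_l$ by its half with root $y_l(Q)+4^{-l}D_lP_l(u)$. This half exists by Lemma 4.1(b).

*Step 2: refill.* Suppose $Q$ is waiting at $k$. If $t<\tau$, keep the refill and deadline. If $t=\tau$, replace $\mathcal B_k$ by
$$\mathcal E_{(N_tu_k)\bmod p}\ \text{ if }k\le l,\qquad \mathcal E_0\ \text{ if }k>l,$$
and then delete the refill and deadline.

*Step 3: reset.* Perform this step exactly when Step 1 has reduced the depth of $\mathcal B_l$ to zero. Whether this happens depends on $Q$ and $l$, but not on $u$. If $Q$ was waiting at $k$, then (5.1) forces $l<k$. So in all cases $\mathcal B_1,\dots,\mathcal B_{l-1}$ are unchanged and have positive depth.

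Discard the reserves with index greater than $l$, and any existing refill and deadline. Using Lemma 5.1, make the following choices once for the pair $(Q,l)$.

1. For each of the two vectors $y_l(Q)\pm z_l$, choose a refill whose roots have that mean, independent of $z_0,\mathcal B_1,\dots,\mathcal B_{l-1}$.
2. Choose $\tau'\ge t+1$ such that $N_{\tau'}$ is at least the length of each of these two refills.
3. Choose successively new reserves $\mathcal B_{l+1},\dots,\mathcal B_n$ in $U$ of depth $\tau'+2$. Make them independent of each other, of $z_0,\mathcal B_1,\dots,\mathcal B_{l-1}$, and of both refills.

Each child of type $l$ receives these new reserves, the deadline $\tau'$, and the refill corresponding to its own root of $\mathcal B_l$.

**Verification.** If Step 3 is performed, the child has a valid state waiting at $l$, by construction.

Suppose Step 3 is not performed. Steps 1 and 2 preserve all the independence requirements, and no reserve has newly reached depth zero. If $Q$ was ready, or was waiting with $t=\tau$, the child is ready. If $Q$ was waiting with $t<\tau$, the child waits at the same index. Condition (5.1) persists, because each depth falls by at most one while $t$ increases by one.

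Finally, let $j\le l$. Step 3 does not change $\mathcal B_j$, and Steps 1 and 2 change its root by exactly the vector in Lemma 4.1(b). This is (C1). For $j>l$, the reserve $\mathcal B_j$ is unchanged, replaced by $\mathcal E_0$, or replaced in Step 3. None of these outcomes depends on $u$. This is (C2). ∎

Section 2 and Propositions 3.3, 4.2 and 5.2 together prove **Theorem B**.

## 6. Proofs of Theorems A and C

### The Cantor test space

Rescale $T_n$ to have diameter at most $2^{-n}$. Let $T_\infty$ be a single point, and let
$$T=\bigsqcup_{1\le n\le\infty}T_n .$$
For $n<m\le\infty$, declare the distance between any point of $T_n$ and any point of $T_m$ to be $2^{-n}$. This defines a compact metric space that is totally disconnected and has no isolated points. By Theorem B, it embeds into no RNP space.

Suppose that subsets $K_n\subset T_n$ all embed into $X$ with distortion at most $600$. Normalize the embeddings to be $1$-Lipschitz with $600$-Lipschitz inverses. Fix a unit vector $v\in X$, and translate the image of $K_n$ into the closed ball of radius $2^{-n}$ about $10\cdot2^{-n}v$. Send $T_\infty$ to $0$.

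For $n<m\le\infty$, the distances between points of the $n$-th and $m$-th images lie between $3\cdot2^{-n}$ and $11\cdot2^{-n}$. Hence
$$c_X\Big(T_\infty\cup\bigcup_nK_n\Big)\le6600. \tag{6.1}$$
Taking $K_n=T_n$ proves the first assertion of Theorem A.

### The geodesic test space

For $j\ge0$, choose a finite set $V_j\subset T$ such that every point of $T$ is within $2^{-j}$ of $V_j$. Consider the unordered pairs of distinct points $p,q$ such that, for some $j$, both lie in $V_j\cup V_{j+1}$ and $d(p,q)\le3\cdot2^{-j}$. To each such pair attach one arc of length $d(p,q)$.

Give the resulting space $\widehat T$ the largest metric extending those of $T$ and of the arcs. The lengths of the arcs tend to zero, so $\widehat T$ is compact.

Let $x,y\in T$ with $2^{-j-1}<d(x,y)\le2^{-j}$, and let $x_i,y_i$ be nearest points in $V_i$. The arcs through $\dots,x_{j+1},x_j,y_j,y_{j+1},\dots$ form a path from $x$ to $y$ of length at most $9\cdot2^{-j}\le18\,d(x,y)$. So the length metric of $\widehat T$ lies between $d$ and $18d$. By compactness it is geodesic. Since $\widehat T\supset T$, it embeds into no RNP space.

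Let $X$ fail the RNP. A closed hyperplane $Y\subset X$ also fails the RNP, and $X$ is isomorphic to $Y\oplus_\infty\mathbb R$ with an absolute constant. Put $D=10^4$, and choose $f:T\to Y$ with $d(x,x')\le\|f(x)-f(x')\|\le D\,d(x,x')$. Extend $f$ affinely over each arc. The extension is $D$-Lipschitz, and it does not decrease distances within an arc.

Enumerate the arcs as $I_1,I_2,\dots$. By Riesz's lemma, choose unit vectors $v_i\in Y$ at distance at least $1/2$ from the finite-dimensional space spanned by $f(I_1\cup\dots\cup I_i)$ and $v_1,\dots,v_{i-1}$. Put $\eta(x)=d(x,T)$. Define $g=(f,0)$ on $T$, and
$$g(x)=\big(f(x)+\eta(x)v_i,\ \eta(x)\big)\qquad(x\in I_i).$$
Points not on a common arc satisfy $d(x,x')\ge\eta(x)+\eta(x')$. It follows that $g$ is $(D+1)$-Lipschitz.

Put $\delta=\|g(x)-g(x')\|$, so that $|\eta(x)-\eta(x')|\le\delta$. If $x$ and $x'$ lie on one arc, then $d(x,x')\le\|f(x)-f(x')\|\le2\delta$.

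Otherwise $\eta(x)+\eta(x')\le5\delta$. This is clear if one of the points lies in $T$. If $x\in I_i$ and $x'\in I_{i'}$ with $i'<i$, it follows from the choice of $v_i$, which gives $\eta(x)\le2\delta$. Taking nearest points $p,p'\in T$, we obtain
$$d(x,x')\le5\delta+\|f(p)-f(p')\|\le5\delta+\delta+5(D+1)\delta.$$
So $g$ has distortion bounded by an absolute constant. This completes the proof of **Theorem A**. ∎

### Proof of Theorem C(1)

Let $Y=(\bigoplus_m\ell_\infty^m)_{\ell_2}$. By (6.1), it suffices to fix $n$ and find compact sets $K\subset T_n$, with $\mu(T_n\setminus K)$ arbitrarily small, that embed into $Y$ with distortion at most $600$.

For $1\le k\le n+2$, consider the Borel sets
$$E_{k,t}=\{x\in T_n:l_i(x)\ge k\text{ for all }i\ge t,\text{ with equality infinitely often}\}.$$
They increase with $t$, are disjoint for different $k$, and cover $T_n$. By inner regularity, we can choose $t_0$ and compact sets $K^k\subset E_{k,t_0}$ whose union $K$ omits as little measure as we wish. Increase $t_0$ so that no node of generation $t_0$ belongs to two different sets $K^k$.

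By compactness, for each $t$ there is $q(t)>t$ with the following property: for every $k$ and every $x\in K^k$, some $i\in[t,q(t))$ has $l_i(x)=k$.

Choose $J$ with range in one summand of $Y$, and let $z_0$ be a coordinate vector, with its coordinate functional, in another summand. Any unused summand of dimension at least $m$ contains a reserve of depth $m$ in its unit ball. To obtain one, take root $0$ and $z_\omega=e_{|\omega|+1}$, with the coordinate functionals. Reserves in different summands are independent.

We label the nodes of $K$ by the roots and first directions of such reserves, as in Section 5. Start with $n$ independent reserves of depth $q(t_0)$, and use these rules.

* At a node of $K^k$ of generation at least $t_0$, with $k\le n$, let $k$ be idle and put $\zeta=0$. At all other nodes, no index is idle.
* On passing to a child, spend as in Step 1 of Section 5.
* On passing from a node of generation $t$ with idle index $k$ to a child of type $k$, replace $\mathcal B_{k+1},\dots,\mathcal B_n$ by reserves of depth $q(t+1)$ in unused summands. Use the same reserves for all such children.

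Along $K^k$, reserves of index at most $k$ are never spent after generation $t_0$. Reserves of larger index are replaced before they run out, by the choice of $q$. The rules are therefore well defined, and they satisfy (C1) and (C2). Proposition 4.2 completes the proof. ∎

### Proof of Theorem C(2)

Rescale each $T_n$, $n<\infty$, to have diameter at most $1$. On their disjoint union, put distance $2^{\max(m,n)}$ between points of $T_m$ and $T_n$ when $m\ne n$. The resulting space is proper. Each $T_n$ is an open subset and bi-Lipschitz embeds into $\mathbb R^{n+1}$. By Theorem B, the union embeds into no RNP space. ∎

**Remark.** The space $T$ contains Euclidean grids of every dimension, so it is not doubling. We do not determine whether a doubling test space for the RNP exists, or whether reflexivity has a test space [9, Problem 1.5].
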